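\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\DeclareMathOperator*{\Res}{Res}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Sp}{\mathcal S}
\newcommand{\Cu}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cJ}{\mathcal J}
\newcommand{\Aut}{\mathrm{Aut}}

\title{Intersection numbers of spectral curves\\ with arbitrary admissible ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We express the symplectic invariants of every admissible spectral curve as integrals of tautological classes on the moduli space of curves. The branchpoints may have any order, and $y$ may have poles there. A branchpoint of type $(r,s)$, with $r\equiv\pm1 \bmod s$, contributes a cohomological field theory $w^{(r,s)}$, which we construct explicitly in the Chow ring. The existence of these classes was conjectured by Borot, Kramer and Sch\"uler. It was known for $s=r+1$ (Witten's class) and $s=r-1$ (the Theta class). When all branchpoints have type $(2,3)$, our formula is Eynard's.
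\end{abstract}

\section{Introduction}

The topological recursion \cite{EO} associates differential forms $W_n^{(g)}$ and numbers $F_g$ to a spectral curve. Eynard showed that they are intersection numbers on $\Mb_{g,n}$, first for one branchpoint \cite{E11} and then for several \cite{E14}. The result was identified with Givental's formula in \cite{DOSS}. These theorems assume that the curve looks like $y=\sqrt x$ at each branchpoint.

The recursion itself was later extended to higher ramification \cite{BHLMR,BE}. The local model is then the $(r,s)$ curve
\begin{equation}\label{rs}
x=\frac{z^r}{r},\qquad y=z^{s-r},\qquad B=\frac{dz\,dz'}{(z-z')^2},
\end{equation}
with $1\le s\le r+1$ coprime to $r$. It gives symmetric forms exactly when $r\equiv\pm1\bmod s$ \cite{BBCCN}. Such pairs are called admissible.

Two series of admissible pairs are understood. For $s=r+1$ the recursion computes integrals of Witten's $r$-spin class \cite{DNOPS,CCGG}, and Eynard's formula was extended to such branchpoints in \cite{BKS}. For $s=r-1$ it computes integrals of the Theta class \cite{N,CN,CGG}. For the other pairs, starting with $(3,1)$, $(5,2)$ and $(5,3)$, the existence of suitable Chow classes is Conjecture 7.23 of \cite{BKS}. The corresponding question for arbitrary admissible curves is asked in \cite[\S1.2]{BBCKS}. The classes $\Theta^{r,s}$ of \cite{BCGS} do not answer it. They belong to a different recursion, whose output differs from the present one for $s\ne r-1$, and \cite{BCGS} records the problem as open.

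\medskip
In this article we construct the missing classes and extend Eynard's formula to all admissible curves.

\medskip\noindent
{\bf Theorem \ref{main}.} {\it For every admissible spectral curve and $2g-2+n>0$,
\[
W_n^{(g)}(z_1,\dots,z_n)=\sum_\Gamma\frac1{|\Aut\,\Gamma|}\sum_{a,j,d}\int_{\Mb_\Gamma}\prod_{\rm vertices}\Lambda^{a_v}\prod_{\rm edges}\hat B(\psi,\psi')\prod_{i=1}^n\psi_i^{d_i}\,d\hat\xi_{a_i,j_i,d_i}(z_i).
\]}

The notation is explained in Section \ref{secmain}. The class $\Lambda^a$ is built from the expansion of $y\,dx$ at the branchpoint $a$ and from the cohomological field theory $w^{(r,s)}$ of Theorem \ref{classes}.

Most of the work lies in constructing $w^{(r,s)}$. We deform \eqref{rs} into curves to which Eynard's formula applies. The individual terms of that formula have poles in the deformation parameters. We show that the poles cancel in the Chow ring, before any integration.

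Several ideas are borrowed. The suggestion to approach the problem by limits is made in \cite{BBCKS}. The deformations of \eqref{rs} studied there retain, in general, branchpoints of type $(r',1)$, which we have to remove. Our curves have the shape of those of weighted Hurwitz theory \cite{ACEH}, and for $s=1$ of the Gaiotto curves in \cite{BCU}. Extending across a discriminant by the cubic singularity and Hartogs' theorem is a method of Milanov \cite{M} and Janda \cite{J18}. At poles of $y$ we adapt a degeneration due to Genlik and Janda \cite{GJ}. The passage from local models to general curves follows \cite{BBCCN,BKS}.

\section{Spectral curves and their invariants}

\subsection{Spectral curves}

\begin{definition}
A spectral curve $\Sp=(\Cu,x,y,B)$ consists of a Riemann surface $\Cu$, a holomorphic function $x$ with finitely many critical points, a meromorphic function $y$, and a symmetric bidifferential $B$ whose only singularity is $dz\,dz'/(z-z')^2$ on the diagonal. The critical points of $x$ are called branchpoints.
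\end{definition}

The surface need not be compact or connected, and only germs at the branchpoints matter. In particular a multiple pole of $x$ can be included as a branchpoint, by using $1/x$ near it and keeping the form $y\,dx$. For $\Cu\subset\mathbb C$, the kernel in \eqref{rs} is called standard.

\subsection{Branchpoints}

Near a branchpoint $a$, choose a coordinate $\zeta$ and define the times $t_{a,k}$ by
\[
x=x(a)+\frac{\zeta^{r}}{r},\qquad y\,dx=\sum_k t_{a,k}\,e_{a,k},\qquad e_{a,k}=\zeta^{k-1}d\zeta .
\]
Let $s$ be the smallest $k$ not divisible by $r$ with $t_{a,k}\neq0$. The pair $(r,s)=(r_a,s_a)$ is the type of $a$. Terms with $r\,|\,k$ cancel from the recursion below. When working near $a$ we delete those with $k<s$.

\begin{definition}
A pair $(r,s)$ is \emph{admissible} if $r\ge2$, $1\le s\le r+1$ and $r\equiv\pm1\bmod s$. A curve is admissible if the types of all its branchpoints are. A curve is \emph{simple} if at each branchpoint $dx$ has a simple zero, $y$ is holomorphic and $dy\ne0$. Its branchpoints then have type $(2,3)$.
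\end{definition}

For $z$ near $a$ and $z'$ near $b$, write
\[
B(z,z')=\delta_{ab}\frac{d\zeta\,d\zeta'}{(\zeta-\zeta')^2}+\sum_{k,l\ge1}B_{a,k;b,l}\,e_{a,k}(z)\,e_{b,l}(z').
\]
For $k\ge1$ put $d\xi_{a,k}(z)=-\Res_{z'\to a}B(z,z')\,\zeta(z')^{-k}$. The expansions as $z'\to a$ and as $z\to b$ are, respectively,
\begin{equation}\label{xi}
B(z,z')=-\sum_k d\xi_{a,k}(z)\,e_{a,k}(z'),\qquad
d\xi_{a,k}=\delta_{ab}\,d(\zeta^{-k})-\sum_l B_{a,k;b,l}\,e_{b,l}.
\end{equation}

\subsection{Symplectic invariants}

Set $W_1^{(0)}=y\,dx$, $W_2^{(0)}=B$ and $W_n=\sum_g\hbar^{2g-2+n}W_n^{(g)}$. For disjoint finite sets of points $Z$ and $J$, let
\[
\cW(Z;J)=\sum_{P}\ \prod_{I\in P}W_{|I|}(I),
\]
where $P$ runs over the partitions of $Z\sqcup J$ all of whose blocks meet $Z$. Let $\cW'$ be the same sum with $W_1^{(0)}$ replaced by $0$, and let $\cW'_g$ be its coefficient of $\hbar^{2g-|Z|+|J|}$. For $z$ near $a$, let $\mathfrak f_a(z)$ be the set of the $r_a$ points near $a$ that lie over $x(z)$. The recursion of \cite{BHLMR,BE} is
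\[
W^{(g)}_{n+1}(z_0,J)=-\sum_a\Res_{z\to a}\sum_{\emptyset\ne Z\subset\mathfrak f_a(z)\setminus\{z\}}
\frac{\int_a^zB(z_0,\cdot)}{\prod_{z'\in Z}\big((y(z')-y(z))\,dx(z)\big)}\ \cW'_g(\{z\}\cup Z;J).
\]
For $g\ge2$ we set $F_g=W_0^{(g)}=\frac1{2-2g}\sum_a\Res_a\Phi\,W_1^{(g)}$, where $d\Phi=y\,dx$. We use the recursion only through the following characterization.

\begin{theorem}[{\cite{BBCCN}; see also \cite[\S2]{BBCKS}}]\label{loop}
For an admissible curve, the $W_n^{(g)}$ with $n\ge1$ and $2g-2+n>0$ are the unique symmetric forms that are finite linear combinations of products $\prod_i d\xi_{a_i,k_i}(z_i)$ and satisfy the loop equations
\begin{equation}\label{loopeq}
\sum_{Z\subset\mathfrak f_a(z),\ |Z|=i}\cW(Z;J)=O\big(\zeta^{\,r+r\lfloor s(i-1)/r\rfloor}\big)\Big(\frac{d\zeta}{\zeta}\Big)^i,\qquad 1\le i\le r,
\end{equation}
for every $J$ and every branchpoint $a$, where $(r,s)$ is the type of $a$.
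\end{theorem}

Statements involving $\hbar$ are always meant coefficient by coefficient.

\section{Intersection numbers}

\subsection{Definitions}

Let $R^*(\Mb_{g,n})$ be the tautological subring of the Chow ring, with complex coefficients. It is finite dimensional, so holomorphic functions with values in it make sense. We write $d_{g,n}=3g-3+n$. The map $\pi$ forgets the last marked point, and $\pi_l$ forgets the last $l$. As usual $\kappa_k=\pi_*\psi_{n+1}^{k+1}$, so that $\kappa_0=2g-2+n$. A stable graph $\Gamma$ has a gluing map $\iota_\Gamma:\Mb_\Gamma=\prod_v\Mb_{g_v,n_v}\to\Mb_{g,n}$.

Let $\Sp$ be a simple curve. The formal Laplace transform at $a$ of a holomorphic form $\phi=\sum_{k\ge0}\phi_k\zeta^kd\zeta$ is
\[
\hat\phi_a(u)=\sum_{k\ge0}(2k-1)!!\,\phi_{2k}\,u^k .
\]
Let $\hat B_{ab}(u,v)$ be the transform in both variables of $B-\delta_{ab}\,d\zeta\,d\zeta'/(\zeta-\zeta')^2$. Define the dual times by $\widehat{dy}_a(u)=\exp(-\sum_{k\ge0}\tilde t_{a,k}u^k)$.

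\begin{definition}
For forms $\phi_1,\dots,\phi_n$ holomorphic near the branchpoints, the class of the simple curve $\Sp$ is
\begin{equation}\label{Omega}
\Omega_{g,n}(\phi_1,\dots,\phi_n)=\sum_\Gamma\frac1{|\Aut\,\Gamma|}\sum_{(a_v)}\iota_{\Gamma*}\Big[\prod_ve^{\sum_k\tilde t_{a_v,k}\kappa_k}\prod_{\rm edges}\hat B_{a_va_{v'}}(\psi,\psi')\prod_{i=1}^n\hat\phi_{i,a_i}(\psi_i)\Big].
\end{equation}
Here $\Gamma$ runs over the stable graphs of type $(g,n)$, each vertex $v$ is labelled by a branchpoint $a_v$, and $a_i$ is the label of the vertex carrying the leg $i$.
\end{definition}

Replacing $\zeta$ by $-\zeta$ multiplies a vertex by $(-1)^{2g_v-2+n_v}(-1)^{n_v}=1$, so the class does not depend on this choice.

\subsection{Known results}

Besides Theorem \ref{loop}, we rely on two theorems.

\begin{theorem}[\cite{E11,E14}; see also \cite{DOSS}]\label{eyn}
For a simple curve, $n\ge1$ and $2g-2+n>0$,
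\[
W_n^{(g)}(z_1,\dots,z_n)=(-1)^n\int_{\Mb_{g,n}}\Omega_{g,n}\big(B(z_1,\cdot),\dots,B(z_n,\cdot)\big).
\]
\end{theorem}

The powers of $2$ in \cite{E11} are absorbed by our choice $x=x(a)+\zeta^2/2$.

The second theorem is the set of Pixton's relations. Let
\[
H_0(u)=\sum_{l\ge0}\frac{(6l)!}{(2l)!\,(3l)!}(-u)^l=e^{-\sum_{k\ge1}h_ku^k},\qquad
H_1(u)=\sum_{l\ge0}\frac{1+6l}{1-6l}\,\frac{(6l)!}{(2l)!\,(3l)!}(-u)^l .
\]

\begin{theorem}[\cite{PPZ} in cohomology, \cite{J17} in Chow]\label{pixton}
Let $j_1,\dots,j_n\in\{0,1\}$. Form a sum like \eqref{Omega} with vertices labelled by signs $\delta=\pm1$, vertex weights $(2\delta)^{g_v-1}e^{\sum_kh_k\delta^k\kappa_k}$, leg weights $\delta^{j_i}H_{j_i}(\delta\psi_i)$, and edge weights
\[
\frac{\delta+\delta'-H_0(\delta\psi)\,\delta'H_1(\delta'\psi')-\delta H_1(\delta\psi)\,H_0(\delta'\psi')}{\psi+\psi'} .
\]
Its component $\mathcal R^d_{g,j}$ of degree $d$ vanishes when $3d>g-1+\sum_ij_i$.
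\end{theorem}

\subsection{Main theorem}\label{secmain}

Fix an admissible pair and write $r=ms+\varepsilon$ with $\varepsilon=\pm1$ and $m\ge1$. If $s\le2$, take $\varepsilon=1$. Let $\Sp_\tau$ be the curve $\Cu=\mathbb C$ with the standard kernel and
\begin{equation}\label{family}
Y=z^s+\sum_{k=1}^{s-1}c_kz^k,\qquad x=\frac{z^{\varepsilon}}{r}\prod_{j=1}^m(Y-q_j),\qquad y=\frac{Y}{rx}.
\end{equation}
If $\varepsilon=-1$ we impose $q_m=0$. The other $q_j$ are called free. The parameters $\tau=(c,q)$ range over an affine space $T$. The function $x$ is always a polynomial of degree $r$, and $\Sp_0$ is the curve \eqref{rs}. Let $T^\circ\subset T$ be the set where both $x$ and $x'$ have simple roots. We will see that $T^\circ$ is dense and that $\Sp_\tau$ is simple for $\tau\in T^\circ$.

Put $(j)_{r,d}=j(j+r)\cdots(j+(d-1)r)$, with $(j)_{r,0}=1$, and
\[
D=d_{g,n}+\frac{k_1+\dots+k_n-s(2g-2+n)}{r}.
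\]

\begin{theorem}\label{classes}
Let $2g-2+n>0$ and $k_1,\dots,k_n\ge1$. For $\tau\in T^\circ$, the component of degree $D$ of the class $\Omega_{g,n}(z^{k_1-1}dz,\dots,z^{k_n-1}dz)$ of $\Sp_\tau$ does not depend on $\tau$. Call it
\[
w_{g,n}(k_1,\dots,k_n)=w^{(r,s)}_{g,n}(k_1,\dots,k_n)\in R^D(\Mb_{g,n}),
\]
with value $0$ if $D$ is not a nonnegative integer. These classes are symmetric, have rational coefficients, and have the following properties.
\begin{enumerate}
\item[(i)] They vanish if $r$ divides some $k_i$. If $k_i=rd+j$ with $1\le j\le r-1$, then
\[
w_{g,n}(\dots,k_i,\dots)=(j)_{r,d}\,\psi_i^d\,w_{g,n}(\dots,j,\dots).
\]
\item[(ii)] They form a cohomological field theory of rank $r-1$ with pairing $\delta_{j+j',r}$. That is, the pull-backs of $w_{g,n}(k)$ by the two kinds of gluing maps are
\[
\sum_{j=1}^{r-1}w_{g-1,n+2}(k,j,r-j),\qquad
\sum_{j=1}^{r-1}w_{g_1,n_1+1}(k_{I_1},j)\times w_{g_2,n_2+1}(k_{I_2},r-j).
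\]
\item[(iii)] $w_{g,n+1}(k_1,\dots,k_n,s)=\psi_{n+1}\,\pi^*w_{g,n}(k_1,\dots,k_n)$.
\item[(iv)] For $n\ge1$, the invariants of the $(r,s)$ curve \eqref{rs} are
\begin{equation}\label{model}
W_n^{(g)}(z_1,\dots,z_n)=\sum_{k_1,\dots,k_n\ge1}\ \prod_{i=1}^nd(z_i^{-k_i})\int_{\Mb_{g,n}}w_{g,n}(k_1,\dots,k_n).
\end{equation}
\end{enumerate}
\end{theorem}

Up to conventions of sign and normalization, these are the classes asked for in \cite[Conjecture 7.23]{BKS}.

Now let $\Sp$ be any admissible curve. At a branchpoint $a$ of type $(r,s)$ we regard $w^{(r,s)}$ as multilinear in holomorphic forms, with $e_{a,k}$ standing for the index $k$. We define the following objects.

\medskip\noindent$\bullet$ The class of the branchpoint. With $\rho_a=-\sum_{k>s}(t_{a,k}/t_{a,s})\,e_{a,k}$, it is
\begin{equation}\label{Lambda}
\Lambda^a_{g,n}(j_1,\dots,j_n)=t_{a,s}^{2-2g-n}\sum_{l\ge0}\frac1{l!}\,\pi_{l*}\,w^{(r,s)}_{g,n+l}(j_1,\dots,j_n,\rho_a,\dots,\rho_a).
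\end{equation}
The sum is finite, since each $\rho_a$ raises the degree of the push-forward by at least $1/r$.

\medskip\noindent$\bullet$ The forms $d\hat\xi_{a,j,d}=(j)_{r_a,d}\,d\xi_{a,r_ad+j}$.

\medskip\noindent$\bullet$ The Laplace transform of the kernel,
\[
\hat B_{a,j;b,j'}(u,v)=\sum_{d,d'\ge0}(j)_{r_a,d}\,(j')_{r_b,d'}\,B_{a,r_ad+j;\,b,r_bd'+j'}\,u^dv^{d'}.
\]

\begin{theorem}\label{main}
For every admissible spectral curve and $2g-2+n>0$,
\begin{equation}\label{maineq}
\boxed{\begin{aligned}
W_n^{(g)}(z_1,\dots,z_n)={}&\sum_\Gamma\frac1{|\Aut\,\Gamma|}\sum_{a,j,d}\ \prod_{i=1}^nd\hat\xi_{a_i,j_i,d_i}(z_i)\int_{\Mb_\Gamma}\prod_{i=1}^n\psi_i^{d_i}\\
&\times\prod_v\Lambda^{a_v}_{g_v,n_v}\big((j_h)_{h\in v}\big)\prod_{{\rm edges}\ \{h,h'\}}\hat B_{a_h,j_h;a_{h'},j_{h'}}(\psi_h,\psi_{h'}).
\end{aligned}}
\end{equation}
The inner sum is over a branchpoint $a_v$ for each vertex, an index $1\le j_h\le r_{a_h}-1$ for each half-edge or leg $h$, and integers $d_i\ge0$. Here $a_h$ is the label of the vertex of $h$. For $n=0$ and $g\ge2$ the formula gives $F_g$.
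\end{theorem}

Theorem \ref{classes} is proved in Section \ref{secclasses}, and Theorem \ref{main} in Section \ref{secproof}.

\subsection{Using the formula}

The integral of $w_{g,n+l}(k_1,\dots,k_n,k_1',\dots,k_l')$ vanishes unless
\begin{equation}\label{dim}
\sum_{i=1}^nk_i+\sum_{i=1}^l(k_i'-s)=s(2g-2+n).
\end{equation}
So each $W_n^{(g)}$ involves finitely many times and finitely many coefficients of $B$.

\medskip\noindent$\bullet$ For type $(2,3)$, the family \eqref{family} has $x$ quadratic and $y=z$, so $w_{g,n}(1,\dots,1)=1$. Then \eqref{Lambda} is the usual expression of $e^{\sum\tilde t_k\kappa_k}$ by push-forwards of $\psi$ classes, and \eqref{maineq} is Eynard's formula.

\medskip\noindent$\bullet$ For type $(r,1)$ and $g=0$ we have $D>d_{0,n}$, so no vertex of genus $0$ contributes.

\medskip\noindent$\bullet$ Take one branchpoint of type $(5,3)$, with $y\,dx=t_3\zeta^2d\zeta$ and any kernel. The values computed in Section \ref{secex} give
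\[
W_3^{(0)}=\frac2{t_3}\,d\xi_1(z_1)\,d\xi_1(z_2)\,d\xi_1(z_3),\qquad
W_1^{(1)}=\frac1{t_3}\Big(\frac13\,d\xi_3+B_{1;1}\,d\xi_1\Big).
\]

\section{The $(r,s)$ curve, proof of Theorem \ref{classes}}\label{secclasses}

\subsection{Two lemmas}

The first lemma collects formal properties of \eqref{Omega}. It is proved in Appendix \ref{appA}. We write $\phi$ for $(\phi_1,\dots,\phi_n)$.

\begin{lemma}\label{formal}
Let $\Sp$ be simple, and let $h$ be a function holomorphic near the branchpoints.
\begin{enumerate}
\item[(a)] $\Omega_{g,n}(\dots,h\,dx)=\psi_n\,\Omega_{g,n}(\dots,dh)$. Adding a holomorphic form $f(x)\,dx$ to $dy$ or to some $\phi_i$ near a branchpoint does not change $\Omega_{g,n}$. For fixed $(g,n)$, only jets of bounded order of $\phi_i$ and $B$ at the branchpoints enter.
\item[(b)] $\Omega_{g,n+1}(\phi,y\,dx)=\psi_{n+1}\,\pi^*\Omega_{g,n}(\phi)$.
\item[(c)] If $y$ is replaced by $y+\nu h$, then $\partial_\nu\Omega_{g,n}(\phi)=-\pi_*\Omega_{g,n+1}(\phi,h\,dx)$.
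\item[(d)] Let $\Omega'$ be the class obtained with another kernel $B'$. Then
\[
\Omega_{g,n}(\phi)=\sum_\Gamma\frac{1}{|\Aut\,\Gamma|}\,\iota_{\Gamma*}\prod_v\Omega'_{g_v,n_v},
\]
with $\phi$ inserted on the legs and the holomorphic form $B-B'$ on each edge.
\item[(e)] Suppose that $B$ is standard, and put $\Delta=\frac{x'(z)-x'(z')}{z-z'}\,dz\,dz'$. Then
\[
(u+v)\hat B_{ab}(u,v)=\delta_{ab}-\hat\Delta_{ab}(u,v),
\]
and the pull-back of $\Omega$ by a gluing map is obtained by inserting $\Delta$ at the two branches of the node.
\end{enumerate}
\end{lemma}

The second lemma concerns germs of families. Let $\Cu$ be a finite disjoint union of discs, and let $x,y,B$ depend holomorphically on a parameter $\tau$ near a point $\tau_0$ of a complex manifold. Assume that at $\tau_0$ the zeros of $dx$ are the centres of the discs, and that the curve is simple for $\tau$ outside a proper analytic subset. We say that a disc is

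\medskip\noindent$\bullet$ of \emph{Airy type} if $y$ is holomorphic in $(z,\tau)$ and $dy\ne0$, the zero of $dx$ having any order;

\smallskip\noindent$\bullet$ of \emph{Bessel type} if $1/y$ is holomorphic in $(z,\tau)$, and at $\tau_0$ both $1/y$ and $dx$ have a simple zero at the centre.

\medskip\noindent
A family of forms $\phi$ is \emph{holomorphic} if it is so in $(z,\tau)$. It is \emph{logarithmic} if it is holomorphic on the Airy discs and $\phi/y$ is holomorphic on the Bessel discs.

\begin{lemma}\label{ext}
Suppose that each disc is of Airy or Bessel type, and that $\phi_1,\dots,\phi_n$ are logarithmic. Suppose also that some $\phi_i$ is holomorphic, or that $d<d_{g,n}$. Then the component of degree $d$ of $\Omega_{g,n}(\phi)$ extends holomorphically to a neighbourhood of $\tau_0$.
\end{lemma}

We deduce this from Pixton's relations in Appendix \ref{appB}.

\subsection{The deformed curve}

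\begin{lemma}\label{generic}
If $x'(a)=0$ and $x(a)\ne0$, then $dy(a)\ne0$. In particular $\Sp_\tau$ is simple for $\tau\in T^\circ$. A generic $\tau$ lies in $T^\circ$ and gives $r-1$ distinct critical values of $x$.
\end{lemma}

\begin{proof}
Consider any polynomial of the form $G=z^\varepsilon P(Y)$, with $P(0)=0$ if $\varepsilon=-1$. We claim that
\begin{equation}\label{star}
G'(a)=0,\quad G(a)\neq0\qquad\Longrightarrow\qquad Y'(a)\ne0 .
\end{equation}
For $a\ne0$ this follows from $G'/G=\varepsilon/z+Y'P'(Y)/P(Y)$. For $a=0$ we must have $\varepsilon=-1$, and then $G(0)=P'(0)Y'(0)$. Taking $G=x$ gives $dy=dY/(rx)\ne0$ at $a$.

If $\varepsilon=-1$ and $m=1$, then $rx$ is an arbitrary monic polynomial, and the last assertion is clear. Otherwise $q_1$ is free. Write $rx=(Y-q_1)G$, and fix the other parameters so that the nonconstant polynomial $G$ has simple roots. For generic $q_1$ the roots of $x$ are then simple. By \eqref{star}, $G'$ and $(GY)'$ have no common root. So the roots of $rx'=(GY)'-q_1G'$ are also simple for generic $q_1$.

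Suppose that two critical points $a,b$ satisfy $x(a)=x(b)$ for $q_1$ in an open set. Differentiating in $q_1$ gives $G(a)=G(b)$. Since $x(a)\ne0$, it follows that $Y(a)=Y(b)$. The formula for $x$ in \eqref{family} then gives $a=b$.
\end{proof}

For each free $q_j$ let $\lambda_j=dY/(Y-q_j)$. In the next lemma, the component of top degree of each class is omitted when $n=0$.

\begin{lemma}\label{entire}
Let $\phi_1,\dots,\phi_n$ be forms polynomial in $z$ and $\tau$. Then $\Omega_{g,n}(\phi)$ and $\Omega_{g,n+1}(\phi,\lambda_j)$ extend holomorphically from $T^\circ$ to $T$.
\end{lemma}

\begin{proof}
Let $T_2\subset T$ be the set where one of the following holds:
\begin{itemize}
\item three of $q_1,\dots,q_m$ coincide;
\item two of them coincide and are a critical value of $Y$;
\item $\varepsilon=1$, and either two of them vanish, or one of them and $Y'(0)$ vanish.
\end{itemize}
This algebraic set has codimension at least $2$. By Hartogs' theorem it suffices to extend near each $\tau_0\notin T_2$.

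By Lemma \ref{formal}(a), near any branchpoint we may replace $y$ by
\[
y_j=y-\frac{q_j}{rx}=\frac{z^{-\varepsilon}}{\prod_{i\ne j}(Y-q_i)},
\]
and $\lambda_j$ by $\lambda_j-dx/x=dy_j/y_j$. We show that after such replacements Lemma \ref{ext} applies.

Let $a$ be a zero of $dx$ at $\tau_0$. If $x(a)\ne0$, a small disc around $a$ is of Airy type by Lemma \ref{generic}, and all the $\lambda_j$ are holomorphic on it. Otherwise $a$ is a multiple root of $x$, and the set $I=\{j:Y(a)=q_j\}$ has one or two elements. Choose any $j\in I$ and use $y_j$. There are four cases.
\begin{itemize}
\item $I=\{j\}$ and $a\ne0$. Then $Y'(a)=0$. The function $y_j$ is holomorphic and nonzero, and $dy_j/y_j=-\varepsilon\,dz/z$ at $a$. The disc is of Airy type.
\item $I=\{j\}$, $a=0$ and $\varepsilon=-1$. Then $j=m$, so $q_j$ is not free, and $y_j$ is $z$ times a unit. The disc is of Airy type.
\item $I=\{j\}$, $a=0$ and $\varepsilon=1$. Then $Y'(0)\ne0$, so $a$ is a double root of $x$. Also $1/y_j$ is $z$ times a unit. The disc is of Bessel type.
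\item $I=\{i,j\}$. Then $Y'(a)\ne0$. We have $a\ne0$: for $\varepsilon=1$ because $\tau_0\notin T_2$, and for $\varepsilon=-1$ because $0$ would be a simple root of $x$. So $a$ is a double root, and $1/y_j$ is $Y-q_i$ times a unit. The disc is of Bessel type.
\end{itemize}
This proves the statement for $\Omega_{g,n}(\phi)$. Now suppose that $\lambda_j$ is inserted. On a disc with $j\notin I$ it is holomorphic. On a disc with $j\in I$ we use $y_j$ for this same $j$. The second case does not occur, and in the other three $dy_j/y_j$ is logarithmic.
\end{proof}

\subsection{The limit of the classes}

Give $z$, $c_k$, $q_j$ the weights $1$, $s-k$, $s$. Then $x$, $y$, $\zeta$, $B$ have weights $r$, $s-r$, $r/2$, $0$. Consider \eqref{Omega} with $\phi_i=z^{k_i-1}dz$. The factor $e^{\tilde t_0\kappa_0}$ has weight $(3r/2-s)(2g_v-2+n_v)$, and the leg $i$ contributes $k_i-r/2$. Each edge, and each unit of degree in the $\psi$ and $\kappa$ classes, contributes $-r$. The component of degree $d$ is therefore homogeneous in $\tau$ of weight
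\[
\Big(\frac{3r}2-s\Big)(2g-2+n)+\sum_i\Big(k_i-\frac r2\Big)-rd=r(D-d).
\]
It is entire by Lemma \ref{entire}, and all parameters have positive weight. So it is zero for $d>D$, it is constant for $d=D$, and it vanishes at $\tau=0$ for $d<D$. Thus $w_{g,n}$ is well defined, and
\begin{equation}\label{limit}
w_{g,n}(k_1,\dots,k_n)=\lim_{\tau\to0}\Omega_{g,n}(z^{k_1-1}dz,\dots,z^{k_n-1}dz).
\end{equation}
For $n=0$ the top degree is omitted here, and $D<d_{g,0}$.

Symmetry is clear. For rational $\tau\in T^\circ$, the coefficients of the decorated graphs in \eqref{Omega} are algebraic and Galois invariant, hence rational.

Property (i) is the limit of Lemma \ref{formal}(a) for $h=z^k$, $k\ge0$. Property (ii) is the limit of Lemma \ref{formal}(e), since $\Delta$ is polynomial and tends to $\sum_{j=1}^{r-1}z^{j-1}z'^{\,r-j-1}dz\,dz'$. For (iii), observe that
\[
y\,dx=\frac Yr\,\frac{dx}x=\frac1r\Big(\varepsilon\,\frac Yz\,dz+m\,dY\Big)+\frac1r\sum_{q_j\ {\rm free}}q_j\lambda_j .
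\]
Insert this in Lemma \ref{formal}(b). The first term is polynomial and tends to $z^{s-1}dz$. The classes $q_j\,\Omega_{g,n+1}(\phi,\lambda_j)$ tend to $0$ by Lemma \ref{entire}. This gives (iii). For $n=0$, both sides of (ii) and of (iii) vanish in the omitted degree.

\subsection{The limit of the loop equations}

It remains to prove (iv). In Theorem \ref{eyn} for $\Sp_\tau$, write $-B(z_i,z)=d_{z_i}\frac{dz}{z_i-z}$. By Lemma \ref{formal}(a), for large $N$ we may replace $1/(z_i-z)$ by
\[
\frac{x'(z_i)^N-x'(z)^N}{(z_i-z)\,x'(z_i)^N},
\]
which is a polynomial in $z$. At $\tau=0$ it equals $\sum_{k=1}^{N(r-1)}z^{k-1}z_i^{-k}$. By \eqref{limit}, the invariants of $\Sp_\tau$ therefore converge to the right side of \eqref{model}, locally uniformly for $z_i\ne0$. That side is symmetric and is a finite sum of the form required in Theorem \ref{loop}. So we only have to show that the limit satisfies \eqref{loopeq}.

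Fix $J\subset\mathbb C^*$. Choose a small closed disc around $0$ in the $x$-plane. For small $\tau$, it contains all critical values in its interior and is disjoint from $x(J)$. Take $\tau$ generic as in Lemma \ref{generic}. Summing over subsets $Z$ of the whole fibre over $x$, define the polynomial in $\eta$
\begin{align}
E_\tau(x,\eta)&=\sum_Z\eta^{r-|Z|}\Big(-\frac{r\hbar x}{dx}\Big)^{|Z|}\cW(Z;J)\label{E1}\\
&=\sum_Z\ \prod_{z\notin Z}\big(\eta-Y(z)\big)\,\Big(-\frac{r\hbar x}{dx}\Big)^{|Z|}\cW'(Z;J).\label{E2}
\end{align}
The two expressions agree because $rx\,W_1^{(0)}/dx=Y$. In the disc, $E_\tau$ can have poles only at the critical values and at $0$.

\medskip\noindent$\bullet$ \emph{At a critical value $x(a)$.} The fibre contains only one branchpoint. Split $Z=Z_1\sqcup Z_2$, where $Z_1$ consists of the points near $a$. Separating the blocks that meet $Z_1$ gives
\[
\cW(Z;J)=\sum_{Z'\subset Z_2,\ J'\subset J}\cW(Z_1;Z'\sqcup J')\ \cW(Z_2\setminus Z';J\setminus J').
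\]
The second factor is holomorphic. By \eqref{loopeq} for type $(2,3)$, the sum of $\cW(Z_1;\cdot)/dx^{|Z_1|}$ over all $Z_1$ of a given size has no pole at $x(a)$. This remains true when the deleted term $y(a)\,dx$ is restored. It holds for all positions of the other points, so the sum is jointly holomorphic in them and in $x$. By \eqref{E1}, $E_\tau$ is holomorphic at $x(a)$.

\medskip\noindent$\bullet$ \emph{At $x=0$.} The covering is unramified, so $\cW'(Z;J)/dx^{|Z|}$ is holomorphic. The sheets fall into groups, with $Y=q_j+O(x)$ on a group of $s_j$ sheets. For $\varepsilon=1$ there are $m$ groups of size $s$, and one of size $1$ with $q_0=0$. For $\varepsilon=-1$ there are $m-1$ groups of size $s$, and one of size $s-1$. In each term of \eqref{E2}, each sheet of the $j$-th group contributes a factor in the ideal $(x,\eta-q_j)$. Hence $E_\tau$ is holomorphic at $0$, and
\begin{equation}\label{div}
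\prod_j(\eta-q_j)^{\max(s_j-k,\,0)}\quad\text{divides}\quad[x^k]\,E_\tau(x,\eta).
\end{equation}

\medskip
Now let $\tau\to0$. The convergence $E_\tau\to E_0$ is uniform on the boundary circle, so the Laurent coefficients converge. Thus $E_0$ has no pole at $0$. Divisibility by monic polynomials of fixed degree passes to the limit, and $\sum_js_j=r$. So \eqref{div} gives
\[
[x^k\eta^{r-i}]\,E_0=0\qquad\text{for}\quad i>\sum_j\min(s_j,k).
\]
For $0\le k<s$, the last sum is $mk+1$ if $\varepsilon=1$ and $k>0$, and it is $mk$ otherwise. In all cases it equals $\lceil kr/s\rceil$. If $1\le i\le r$ and $0\le k\le s(i-1)/r$, then $k<s$ and $i>\lceil kr/s\rceil$. Therefore
\[
[\eta^{r-i}]\,E_0=O\big(x^{1+\lfloor s(i-1)/r\rfloor}\big).
\]
By \eqref{E1} this is \eqref{loopeq}. Theorem \ref{classes} is proved. \qed

\section{Proof of the main theorem}\label{secproof}

We pass from the local models to $\Sp$ by conjugating the loop equations, as in \cite{BBCCN,BKS}.

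\subsection{Loop equations as differential equations}

Write $\alpha=(a,k)$, extend $e_{a,k}$ by $0$ near the other branchpoints, and introduce variables $p_\alpha$. To any symmetric forms $W_n^{(g)}=\sum A_{g,n}[\alpha_1,\dots,\alpha_n]\prod_id\xi_{\alpha_i}(z_i)$, given for $2g-2+n>0$ by finite sums, associate
\[
\cZ=\exp\sum_{g,n,\alpha}\frac{\hbar^{2g-2+n}}{n!}A_{g,n}[\alpha_1,\dots,\alpha_n]\,p_{\alpha_1}\cdots p_{\alpha_n}.
\]
Define the current
\[
\cJ(z)=\hbar^{-1}y\,dx(z)+\sum_\alpha\big(d\xi_\alpha(z)\,\partial_\alpha-e_\alpha(z)\,p_\alpha\big).
\]
By \eqref{xi}, the contraction of two currents is $B$. Let $\cJ(Z)$ be the product of the $\cJ(z)$ for $z\in Z$, defined by Wick's rule. It is the sum, over the partial pairings of $Z$, of a factor $B$ for each pair times the normally ordered product of the remaining currents.

Apply $\prod_{z_i\in J}\big(\sum_\alpha d\xi_\alpha(z_i)\partial_\alpha\big)$ to $\cZ^{-1}\cJ(Z)\cZ$ and set $p=0$. By Leibniz' rule the result is the expansion of $\cW(Z;J)$ for $Z$ near a branchpoint. So \eqref{loopeq} holds for all $J$ if and only if $\sum_{|Z|=i}\cJ(Z)\,\cZ$ satisfies the same bound.

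\subsection{Introducing the times and the kernel}

Let $\cZ_0$ and $\cJ_0$ refer to the disjoint union of the local models, with $y\,dx=t_{a,s_a}e_{a,s_a}$ and all $B_{\alpha;\beta}=0$. Multiplying $y$ by $t$ multiplies $W_n^{(g)}$ by $t^{2-2g-n}$. By Theorem \ref{classes}(iv), the coefficients of $\log\cZ_0$ at $a$ are thus $t_{a,s_a}^{2-2g-n}\int w_{g,n}(k_1,\dots,k_n)$. Put
\[
U=\exp\Big(\frac12\sum_{\alpha,\beta}B_{\alpha;\beta}\,\partial_\alpha\partial_\beta\Big)\exp\Big(-\hbar^{-1}\sum_a\sum_{k>s_a}t_{a,k}\,\partial_{a,k}\Big).
\]
By \eqref{dim}, $\cZ_0$ is a power series in the variables $\hbar^{k/s_a}p_{a,k}$. The translation shifts these by positive powers of $\hbar$. So $U$ acts on such series with finitely many terms at each order in $\hbar$.

From \eqref{xi} we get $U\cJ_0(z)U^{-1}=\cJ(z)$. Restoring normal order adds $\sum B_{\alpha;\beta}e_\alpha e_\beta$ to each contraction, so $U\cJ_0(Z)U^{-1}=\cJ(Z)$. Hence $U\cZ_0$ satisfies the loop equations of $\Sp$.

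The translation replaces the coefficients of $\log\cZ_0$ by
\begin{equation}\label{bracket}
\langle k_1,\dots,k_n\rangle^a_g=t_{a,s}^{2-2g-n}\sum_l\frac1{l!}\int_{\Mb_{g,n+l}}w_{g,n+l}(k_1,\dots,k_n,\rho_a,\dots,\rho_a).
\end{equation}
These vanish for $2g-2+n\le0$, by \eqref{dim}. By Wick's theorem, $\log U\cZ_0$ is then the sum over stable graphs with vertex weights \eqref{bracket} and edge weights $B_{\alpha;\beta}$. Its terms independent of $p$ do not affect the equations. By Theorem \ref{loop}, this graph sum gives the invariants of $\Sp$ for $n\ge1$.

To identify it with \eqref{maineq}, we need, for $k_i=rd_i+j_i$,
\begin{equation}\label{ancestor}
\langle k_1,\dots,k_n\rangle_g^a=\prod_i(j_i)_{r,d_i}\int_{\Mb_{g,n}}\Lambda^a_{g,n}(j_1,\dots,j_n)\prod_i\psi_i^{d_i}.
\end{equation}
This follows from Theorem \ref{classes}(i), provided that $\psi_i$ can be replaced by $\pi_l^*\psi_i$ on $\Mb_{g,n+l}$. Their difference is a sum of divisors on which the point $i$ and $l'\ge1$ forgotten points lie on a rational component. By Theorem \ref{classes}(ii), this component carries a factor $w_{0,l'+2}(j_i,j,\rho_a,\dots,\rho_a)$. Its degree exceeds $d_{0,l'+2}$, so it vanishes. This proves \eqref{ancestor}, and \eqref{maineq} for $n\ge1$.

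\subsection{The case $n=0$}

We have $\sum_a\Res_a\Phi\,d\xi_\alpha=-t_\alpha$. So $(2g-2)F_g$ is the graph sum with one leg, on which $y\,dx=t_{a,s}(e_{a,s}-\rho_a)$ is inserted. This leg cannot lie on a trivalent vertex of genus $0$, by \eqref{dim}.

Suppose that it lies on a vertex of genus $g_v$ with $n_v$ other half-edges. By Theorem \ref{classes}(iii), inserting $t_{a,s}e_{a,s}$ multiplies the $l$-th term of \eqref{bracket} by $2g_v-2+n_v+l$. After a shift of the summation index, inserting $-t_{a,s}\rho_a$ multiplies that term by $-l$. The vertex is therefore multiplied by $2g_v-2+n_v$. These numbers add up to $2g-2$, which gives \eqref{maineq} for $n=0$. \qed

\section{Examples}\label{secex}

\subsection{The first values}

Let $k_1+k_2+k_3=s$, and take $\tau$ generic. Since $dy=dY/(rx)$ at the branchpoints,
\[
w_{0,3}(k_1,k_2,k_3)=\sum_{x'(a)=0}\frac{a^{s-3}}{x''(a)\,y'(a)}=\sum_{x'(a)=0}\Res_{z\to a}\frac{r\,x\,z^{s-3}\,dz}{x'\,Y'} .
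\]
The sum of all finite residues of this form is $1/s$. At a zero of $Y'$ we have $x/x'=\varepsilon z$, so these zeros contribute $\varepsilon r/s$. Hence
\[
w_{0,3}(k_1,k_2,k_3)=-\varepsilon m\,\delta_{k_1+k_2+k_3,s}.
\]

In genus $1$, \eqref{model} gives $W_1^{(1)}=A\,d(z^{-s})$ with $A=\int w_{1,1}(s)$. The loop equation for $i=2$ reads $rsA+\frac r2\sum_\theta\theta/(1-\theta)^2=0$, where $\theta\neq1$ runs over the $r$-th roots of unity. The sum equals $-(r^2-1)/12$, and so
\[
w_{1,1}(s)=\frac{r^2-1}{s}\,\psi_1 .
\]

\subsection{The $(3,1)$ curve}

Let us check the last value against the definition of $w$. The family for $(3,1)$ contains the simple curve $x=z^3/3-z$, $y=1/(z^2-3)$. At $z=1$,
\[
\sqrt2\,\widehat{dz}=1+\tfrac5{48}u+\cdots,\qquad
\sqrt2\,\widehat{dy}=-\tfrac12\big(1+\tfrac{113}{48}u+\cdots\big),\qquad \hat B(0,0)=\tfrac1{48}.
\]
The two branchpoints contribute equally, and
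\[
\int_{\Mb_{1,1}}\Omega_{1,1}(dz)=2\cdot(-2)\Big[\frac1{24}\Big(\frac5{48}-\frac{113}{48}\Big)+\frac12\cdot\frac1{48}\Big]=\frac13=\frac{3^2-1}{24}.
\]

\subsection{Witten's class and the Theta class}

For $s=r\pm1$, the family contains the curves $x=z^r/r-cz$, with $y=z^{\pm1}$ up to a function of $x$. Their classes were identified with the shifted Witten class in \cite{CCGG} and with the deformed Theta class in \cite{CGG}. So in cohomology, and up to normalization, $w^{(r,r+1)}$ is Witten's class and $w^{(r,r-1)}$ is $\Theta^r$. Neither identification was used in the proofs.

\section{Conclusion}

Eynard's formula extends to every admissible spectral curve, with one cohomological field theory for each type of branchpoint. The congruence $r\equiv\pm1\bmod s$ enters through the factor $z^{\pm1}$ in \eqref{family}. This factor is what makes $y_j$ or $1/y_j$ a local coordinate at each degeneration of codimension one.

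The proof also gives tautological relations. For $n\ge1$ and $\tau\in T^\circ$, the components of degree greater than $D$ of the class in Theorem \ref{classes} vanish. By our derivation, they are consequences of Pixton's relations.

Two questions remain. Our construction does not exhibit $w^{(r,s)}$ as an Euler class or a virtual class, as is possible for $s=r\pm1$. Also, we have not treated the further extension of the recursion in \cite{BKS} to singular curves with several components meeting at a branchpoint.

\appendix

\section{Proof of Lemma \ref{formal}}\label{appA}

(a) On monomials one checks that $\widehat{h\,dx}=u\,\widehat{dh}$. A form $f(x)\,dx$ contains only odd powers of $\zeta$, so its transform is $0$. Only $\psi$ and $\kappa$ classes of degree at most $d_{g,n}$ occur, which bounds the order of the jets.

\medskip\noindent
(b), (c) A leg with the insertion $h\,dx$ has weight $\psi\,\widehat{dh}(\psi)$. This kills the graphs in which the leg lies on a trivalent vertex of genus $0$. The other graphs arise by attaching the leg to a vertex of a graph of type $(g,n)$. At that vertex $\kappa_k=\pi^*\kappa_k+\psi^k$, and $\psi\psi'=\psi\,\pi^*\psi'$ for every other half-edge. So the new vertex weight is the pull-back of the old one, multiplied by
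\[
\psi\ \widehat{dh}(\psi)\big/\widehat{dy}(\psi).
\]
Taking $h=y$ gives (b). In general $\widehat{dh}/\widehat{dy}=-\sum_k(\partial_\nu\tilde t_k)u^k$, and $\pi_*\psi^{k+1}=\kappa_k$ gives (c).

\medskip\noindent
(d) Write $\hat B=\hat B'+\widehat{(B-B')}$ on each edge and expand. Then group the terms according to the graph obtained by contracting the edges that carry $\hat B'$.

\medskip\noindent
(e) The form $F=\delta_{ab}\frac{d\zeta'}{\zeta-\zeta'}-\frac{dz'}{z-z'}$ is holomorphic near $(a,b)$, and $d_zF$ is the regular part of $B$. So $u\hat B_{ab}$ is the transform of $F\,dx(z)$. Add the same identity with the variables exchanged. Since $dx=\zeta\,d\zeta$, we find that $(u+v)\hat B_{ab}$ is the transform of $\delta_{ab}\,d\zeta\,d\zeta'-\Delta$.

Now pull back \eqref{Omega} by a gluing map, using the formula for the intersection of boundary strata \cite[Appendix A]{GP}. There are two kinds of terms. In the first, the node splits a vertex. The $\kappa$ classes are additive and both branches keep the label of that vertex, so the node has weight $\delta_{ab}$. In the second, the node is an edge of $\Gamma$. The excess factor then gives it the weight $-(\psi+\psi')\hat B_{ab}(\psi,\psi')$. The sum of the two weights is $\hat\Delta_{ab}(\psi,\psi')$. \qed

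\section{Proof of Lemma \ref{ext}}\label{appB}

We work over a polydisc $V$ around $\tau_0$, so small that the zeros of $dx$ stay in a compact part of $\Cu$. Let $\Sigma\subset V$ be a hypersurface outside which the curves are simple. Call the family \emph{regular} if all the components named in the lemma extend to $V$, for all $(g,n)$ and all logarithmic forms on $\Cu\times V$.

By Lemma \ref{formal}(a), a holomorphic insertion may be replaced by its remainder modulo a high power of the Weierstrass polynomial of $x'$. On each disc it then becomes a polynomial in $z$ with coefficients holomorphic on $V$. In the same way, a holomorphic bidifferential becomes a finite sum of products of holomorphic forms.

\subsection*{Step 1. Changing the kernel}

Regularity does not depend on $B$. Indeed, in Lemma \ref{formal}(d), the graph without edges gives $\Omega'_{g,n}(\phi)$, and every vertex of every other graph has a holomorphic insertion.

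We may therefore take $B=0$ between different discs. The class is then a sum over the discs, which can be treated one at a time. On each disc we may take $B$ standard in any coordinate.

\subsection*{Step 2. Changing $y$}

Suppose that the family is regular, that $h$ is holomorphic, and that $|dh/dy|\le1/2$ at the branchpoints for all $\tau\notin\Sigma$. We claim that the family with $y+h$ is regular.

The class for $y+\nu h$ is holomorphic for $\tau\notin\Sigma$ and $|\nu|<2$. By Lemma \ref{formal}(c), its Taylor series evaluated at $\nu=1$ is
\[
\sum_{l\ge0}\frac{(-1)^l}{l!}\,\pi_{l*}\,\Omega_{g,n+l}(\phi,h\,dx,\dots,h\,dx).
\]
In the degrees under consideration, each term extends to $V$. The series converges locally uniformly on $V\setminus\Sigma$. Near a point of $\Sigma$, choose coordinates in which a set $\{|\tau_1|=\delta,\ |\tau'|\le\delta'\}$ misses $\Sigma$. By the maximum principle the series converges uniformly on $\{|\tau_1|\le\delta,\ |\tau'|\le\delta'\}$. This proves the claim.

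Multiplying $y$ by a nowhere vanishing function $\gamma(\tau)$ multiplies the class by $\gamma^{2-2g-n}$, so it also preserves regularity.

\subsection*{Step 3. The cubic curve}

Take $x=z^3/3-\sigma^2z$, $y=z$ and the standard kernel. At the branchpoint $a=\pm\sigma$ we have $x-x(a)=av^2+v^3/3$ with $v=z-a$. The transform of $\phi$ is the Gaussian expansion of $(2\pi u)^{-1/2}\int e^{-(x-x(a))/u}\phi$. Expanding the cubic term gives
\[
\widehat{(z^jdz)}_a=(2a)^{-1/2}\,a^j\,H_j\Big(-\frac{u}{576\,a^3}\Big),\qquad j=0,1 .
\]
The edge weights follow from Lemma \ref{formal}(e), with $\Delta=(z+z')\,dz\,dz'$. Move the factor $(2a)^{-1/2}$ of each half-edge and leg to its vertex. The vertex then carries $(2a)^{g_v-1}$, and the weights become those of Theorem \ref{pixton}, up to scaling. Precisely, the component of degree $d$ of $\Omega_{g,n}(z^{j_1}dz,\dots,z^{j_n}dz)$ is
\[
(-576)^{-d}\,\sigma^{\,g-1+\sum_ij_i-3d}\ \mathcal R^d_{g,j}.
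\]
By that theorem no negative power of $\sigma$ occurs. The class depends only on $\sigma^2$, so it is a polynomial in $\sigma^2$. Any polynomial insertion reduces to $dz$ and $z\,dz$, by repeated division by $x'$ and Lemma \ref{formal}(a). So this family is regular, and so are its pull-backs by nonzero holomorphic functions $\sigma^2(\tau)$.

\subsection*{Step 4. Discs of Airy type}

If the zero of $dx$ is simple, there is nothing to prove. If it is double, the versality of the cubic unfolding \cite{AGV} gives a coordinate $z$, holomorphic in $\tau$, in which $x=z^3/3-b(\tau)z+c(\tau)$. Write $y=\gamma z+h$, where $\gamma\ne0$ and $dh$ vanishes at the centre for $\tau=\tau_0$. After shrinking, Steps 1, 2 and 3 apply.

For a zero of any order, enlarge the family by adding $\theta_1z+\theta_2z^2+\theta_3z^3$ to $x$, with $\theta$ small. The equations $x'=x''=x'''=0$ determine $\theta$ as a function of $(z,\tau)$. Their solution set is finite over the enlarged base, so its image is an analytic set of codimension at least $2$. Outside this image all zeros of $dx$ have order at most $2$. There the class extends, by Step 1 and the preceding paragraph. By Hartogs' theorem it extends everywhere, and we restrict it to $\theta=0$.

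The lemma is now proved for families with Airy discs only.

\subsection*{Step 5. Discs of Bessel type}

By the Morse lemma with parameters, followed by a translation, we may assume that
\[
x=\frac{z^2}2+\sigma(\tau)\,z+c(\tau),\qquad y=\frac{\gamma(\tau)}z+h,
\]
with $\sigma(\tau_0)=0$, $\gamma(\tau_0)\ne0$ and $h$ holomorphic. At the branchpoint $z=-\sigma$ we have $dh/d(\gamma/z)=O(\sigma^2)$. By Steps 1 and 2, it suffices to treat $y=1/z$ with the standard kernel and with $\sigma$ as the parameter. We may take $\phi_i=z^{k_i-1}dz$ with $k_i\ge0$, where some $k_i\ge1$ or $d<d_{g,n}$. The component of degree $d$ is a Laurent polynomial $f(\sigma)$, and we must show that it has no pole at $0$.

When all $k_i\ge1$, this amounts to the $\kappa$ relations conjectured in \cite{KN}. They were proved in cohomology in \cite{CGG}, and in Chow for $n\geq1$ in \cite{GJ}. We also need $k_i=0$. We therefore give a proof, which is a spectral curve version of the degeneration used in \cite{GJ}.

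Deform $dx$ to
\[
dx=\Big(z+\sigma-\frac\theta z\Big)dz,
\]
keeping $y$, $B$ and the $\phi_i$. Let $f(\sigma,\theta)$ be the resulting component. For fixed $\theta\ne0$ the zeros of $dx$ lie in $\mathbb C^*$, where $y$ is a local coordinate and the $\phi_i$ are holomorphic. By Step 4, $f(\sigma,\theta)$ is an entire function of $\sigma$.

Let $\theta\to0$ with $|\sigma|=1$. One branchpoint $b$ tends to $-\sigma$. The graphs with all vertices labelled $b$ converge uniformly to $f(\sigma)$. The other branchpoint is $a\sim\theta/\sigma$. In the coordinate $v=z/\theta$,
\[
dx=\theta\Big(\theta v+\sigma-\frac1v\Big)dv,\qquad y=\frac1{\theta v},\qquad\phi_i=\theta^{k_i}v^{k_i-1}dv,
\]
and the kernel is standard. The form $dx/\theta$ has a limit with a simple zero at $v=1/\sigma$. So for a holomorphic form that stays bounded in the coordinate $v$, the coefficient of $u^k$ in its transform at $a$ is $O(\theta^{-k-1/2})$. Likewise $e^{\tilde t_{a,0}}=O(\theta^{3/2})$, and $\tilde t_{a,k}=O(\theta^{-k})$ for $k\ge1$.

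Consider a vertex labelled $a$, of genus $g'$ and valence $n'$, carrying a monomial of degree $d'\le d_{g',n'}$ in the $\psi$ and $\kappa$ classes. Together with its half-edges and legs, it contributes
\[
O\big(\theta^{\frac32(2g'-2+n')-\frac{n'}2-d'}\big)=O\big(\theta^{\,d_{g',n'}-d'}\big).
\]
There is a further factor $\theta^{k_i}$ for each of its legs. There is also a factor $\theta$ for each edge joining it to a vertex labelled $b$, because on such an edge $B=\theta\,dv\,dz'/(z'-\theta v)^2$.

A term containing a vertex labelled $a$ therefore tends to $0$, unless all vertices are labelled $a$, all $k_i=0$, and the degree is $d_{g,n}$. That case is excluded by hypothesis. Hence $f(\sigma,\theta)\to f(\sigma)$ uniformly on $|\sigma|=1$. By Cauchy's formula, the coefficients of the negative powers of $\sigma$ in $f(\sigma)$ vanish. \qed

\begin{thebibliography}{99}
\small
\bibitem{ACEH} A. Alexandrov, G. Chapuy, B. Eynard, J. Harnad, Weighted Hurwitz numbers and topological recursion, Comm. Math. Phys. 375 (2020).
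\bibitem{AGV} V. Arnold, S. Gusein-Zade, A. Varchenko, Singularities of differentiable maps, Vol. I, Birkh\"auser, 1985.
\bibitem{BBCCN} G. Borot, V. Bouchard, N. K. Chidambaram, T. Creutzig, D. Noshchenko, Higher Airy structures, $\mathcal W$ algebras and topological recursion, Mem. Amer. Math. Soc. 296 (2024), arXiv:1812.08738.
\bibitem{BBCKS} G. Borot, V. Bouchard, N. K. Chidambaram, R. Kramer, S. Shadrin, Taking limits in topological recursion, arXiv:2309.01654.
\bibitem{BCU} G. Borot, N. K. Chidambaram, G. Umer, Whittaker vectors at finite energy scale, topological recursion and Hurwitz numbers, arXiv:2403.16938.
\bibitem{BKS} G. Borot, R. Kramer, Y. Sch\"uler, Higher Airy structures and topological recursion for singular spectral curves, Ann. Inst. H. Poincar\'e D 11 (2024), 1--146, arXiv:2010.03512.
\bibitem{BCGS} V. Bouchard, N. K. Chidambaram, A. Giacchetto, S. Shadrin, Theta classes: generalized topological recursion, integrability and $\mathcal W$-constraints, arXiv:2505.11291.
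\bibitem{BE} V. Bouchard, B. Eynard, Think globally, compute locally, JHEP 02 (2013) 143.
\bibitem{BHLMR} V. Bouchard, J. Hutchinson, P. Loliencar, M. Meiers, M. Rupert, A generalized topological recursion for arbitrary ramification, Ann. Henri Poincar\'e 15 (2014).
\bibitem{CCGG} S. Charbonnier, N. K. Chidambaram, E. Garcia-Failde, A. Giacchetto, Shifted Witten classes and topological recursion, Trans. Amer. Math. Soc. 377 (2024), 1069--1110.
\bibitem{CN} L. Chekhov, P. Norbury, Topological recursion with hard edges, Internat. J. Math. 30 (2019).
\bibitem{CGG} N. K. Chidambaram, E. Garcia-Failde, A. Giacchetto, Relations on $\Mb_{g,n}$ and the negative $r$-spin Witten conjecture, arXiv:2205.15621.
\bibitem{DNOPS} P. Dunin-Barkowski, P. Norbury, N. Orantin, A. Popolitov, S. Shadrin, Dubrovin's superpotential as a global spectral curve, J. Inst. Math. Jussieu 18 (2019).
\bibitem{DOSS} P. Dunin-Barkowski, N. Orantin, S. Shadrin, L. Spitz, Identification of the Givental formula with the spectral curve topological recursion procedure, Comm. Math. Phys. 328 (2014).
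\bibitem{E11} B. Eynard, Intersection numbers of spectral curves, arXiv:1104.0176.
\bibitem{E14} B. Eynard, Invariants of spectral curves and intersection theory of moduli spaces of complex curves, Commun. Number Theory Phys. 8 (2014).
\bibitem{EO} B. Eynard, N. Orantin, Invariants of algebraic curves and topological expansion, Commun. Number Theory Phys. 1 (2007).
\bibitem{GJ} D. Genlik, F. Janda, From 3-spin to negative $r$-spin: limits of cohomological field theories and tautological relations, arXiv:2609.36509.
\bibitem{GP} T. Graber, R. Pandharipande, Constructions of nontautological classes on moduli spaces of curves, Michigan Math. J. 51 (2003).
\bibitem{J17} F. Janda, Relations on $\Mb_{g,n}$ via equivariant Gromov--Witten theory of $\mathbb P^1$, Algebr. Geom. 4 (2017).
\bibitem{J18} F. Janda, Frobenius manifolds near the discriminant and relations in the tautological ring, arXiv:1505.03419.
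\bibitem{KN} M. Kazarian, P. Norbury, Polynomial relations among kappa classes on the moduli space of curves, arXiv:2112.11672.
\bibitem{M} T. Milanov, Analyticity of the total ancestor potential in singularity theory, Adv. Math. 255 (2014).
\bibitem{N} P. Norbury, A new cohomology class on the moduli space of curves, Geom. Topol. 27 (2023), 2695--2761.
\bibitem{PPZ} R. Pandharipande, A. Pixton, D. Zvonkine, Relations on $\Mb_{g,n}$ via 3-spin structures, J. Amer. Math. Soc. 28 (2015), arXiv:1303.1043.
\end{thebibliography}

\end{document}
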